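\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rmk}[defn]{Remark}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\V{{\mathbb V}}
\def\Hyp{{\mathbb H}}
\def\CC{{\mathcal C}}
\def\HH{{\mathcal H}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\XX{{\mathcal X}}
\def\ZZ{{\mathcal Z}}
\def\bd{{\mathbf d}}
\def\bw{{\textstyle\bigwedge}}
\def\ctr{\mathbin{\lrcorner}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Connectivity and cycles in small degree]{Connectivity and algebraic cycles for complete intersections of small degree}
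\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Nori's connectivity theorem for complete intersections in projective space that does not require the degrees to be large. For equal degrees it holds up to the Hodge level $\ell$, with an error term of order $\sqrt\ell$ that cannot be removed. For intersections of quadrics of sufficiently large Fano index we find the exact dimension above which the classes of all families of cycles come from projective space. As a consequence of the method, the image of the Abel--Jacobi map of a very general intersection of four quadrics in $\P^{2n+1}$, $n\ge 4$, has rank exactly $\binom{2n+3}{3}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\P=\P^{N-1}$ be a smooth complex complete intersection of $r+1$ hypersurfaces of degrees $d_0\ge\dots\ge d_r=d\ge2$, and let $m=N-r-2\ge 1$ be its dimension. The Hodge numbers of $X$ predict the smallest dimension in which $X$ carries interesting algebraic cycles. For quadrics this prediction is correct. Otwinowska \cite{Ot1} proved that the rational Chow groups are trivial in the expected range. Nagel \cite{Na3} used the linear spaces contained in the quadrics to identify the variable cohomology of a general $X$ with the variable intersection cohomology of a double covering. These results leave open which cycles of larger dimension exist on a very general $X$. In the case that is worked out in \cite{Na3}, four quadrics in an odd-dimensional projective space, the first such question is to find the image of the Abel--Jacobi map.

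The standard tool for these questions is Nori's theorem. Let $B\subset\bigoplus_iH^0(\P,\OO(d_i))$ be the open set of equations of smooth complete intersections. For a smooth morphism $T\to B$, let $f:\XX_T\to T$ be the induced family and $\V$ the local system of variable cohomology. Then
$$
H^j(T,\V)\cong{\rm coker}\big(H^{m+j}(\P\times T)\to H^{m+j}(\XX_T)\big)\qquad(j\le m),
$$
so a family of cycles of dimension $c$ has a class in $H^{m-2c}(T,\V)$. Nori \cite{Nori} proved that $H^j(T,\V)=0$ for all $T$ and all $j<m$ if $d$ is sufficiently large. Explicit bounds were given in \cite{Pa,Na2,Vo2,AS}, and the asymptotic behaviour for $d\to\infty$ was studied in \cite{Ot2}. The explicit bounds rest on Castelnuovo--Mumford regularity or on Green's vanishing theorem \cite{Gr1}.

Put
$$
\ell=m-2\max\{0,\lceil N/d\rceil-r-1\}.
$$
If all the degrees are equal, $\ell$ is the level of the Hodge structure $H^m_{\rm var}(X)$. For Fano complete intersections of equal degrees Green's theorem gives vanishing up to about $j=\frac{d}{d+2}\ell$, which is $\ell/2$ for quadrics. Our first result replaces the factor $\frac d{d+2}$ by $1$.

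\medskip\noindent
{\bf Theorem A.} {\em Suppose that $\ell\ge1$. For every smooth morphism $T\to B$ we have}
$$
H^j(T,\V)=0\qquad\text{\em for } j\le \ell+1-4\left\lceil\sqrt{\ell/(d+1)}\,\right\rceil .
$$

A more precise statement is Theorem \ref{thm:conn}. For equal degrees, the generalised Hodge conjecture implies that vanishing fails for $j=\ell$ (Remark \ref{rmk:GHC}). For quadrics it fails earlier, and we can say exactly which cycles are responsible.

A {\em family of cycles} of dimension $c$ is an element $\ZZ\in\CH^{m-c}(\XX_T)_\Q$, with $T$ irreducible and smooth over $B$. We call it {\em ambient} if its cohomology class comes from $\P\times T$ after $T$ is replaced by a dense Zariski open subset. Suppose that $X$ is an intersection of quadrics, and write $\iota=N-2r-2$ for its Fano index. A quadric of corank $a\equiv N\ (2)$ in the linear system contains linear spaces $\Lambda$ of dimension $(N+a)/2-1$. We call $\Lambda\cap X$ a {\em linear section}; its expected dimension is $(\iota+a)/2$. The largest such corank in a general linear system is
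$$
\kappa=\max\{a\ge 0 : a\equiv N\ (2),\ a(a+1)/2\le r\}.
$$
If $r=\kappa(\kappa+1)/2$, the number of quadrics of corank $\kappa$ is finite. By \cite{HT} it equals
$$
\mu=\prod_{i=0}^{\kappa-1}\binom{N+i}{\kappa-i}\Big/\binom{2i+1}{i}.
$$

\medskip\noindent
{\bf Theorem B.} {\em Consider complete intersections of $r+1\ge4$ quadrics with $\iota\ge\kappa$.
\begin{enumerate}
\item[a)] Let $c\ge\iota/2$. A non-ambient family of cycles of dimension $c$ exists if and only if $c\le(\iota+\kappa)/2$. In this range the linear sections form such a family.
\item[b)] Suppose that $r=\kappa(\kappa+1)/2$ and $c=(\iota+\kappa)/2$. Choose one linear section for each of the $\mu$ quadrics of corank $\kappa$. After an \'etale base change, every family of cycles of dimension $c$ is, modulo ambient families, a unique rational linear combination of these $\mu$ families.
\item[c)] In the situation of b), the Griffiths group of cycles of dimension $c$ on a very general $X$ has rank at least $\mu$.
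\end{enumerate}}

\medskip
The hypothesis $\iota\ge\kappa$ holds as soon as $\iota\ge\sqrt{2r}$, and the range $c<\iota/2$ is the one covered by \cite{Ot1}. Part a) gives $H^{r-\kappa}(T,\V)\ne0$ for some $T$. Since $\ell\in\{r-1,r\}$ and $\kappa>\sqrt{2r}-3$, an error term of order $\sqrt\ell$ is necessary in Theorem A.

The case $r=3$, $N$ even lies outside the Green--Voisin theorem \cite{Gr2} and its extension to complete intersections \cite{Na1}. For $N=8$ we have a Calabi--Yau threefold, and the image of the Abel--Jacobi map has infinite rank by a theorem of Voisin \cite{Vo1}. We determine the rank in all higher dimensions.

\medskip\noindent
{\bf Theorem C.} {\em Let $X\subset\P^{N-1}$ be a very general complete intersection of four quadrics, with $N\ge10$ even. The image of the Abel--Jacobi map in $J(X)\otimes\Q$ has dimension $\binom{N+1}{3}$. A basis is given by the cycles $2(\Lambda\cap X)-h^{N/2-2}$, where $h$ is the hyperplane class and one $\Lambda$ is chosen in each quadric of corank two containing $X$.}

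\medskip
The vanishing statements in these theorems concern cohomology classes of families and Abel--Jacobi invariants. We do not prove the corresponding statements for Chow groups, nor any new case of the generalised Hodge conjecture.

The reduction of Theorem A to coherent cohomology is Nori's. Our input is a vanishing theorem for tensor products of syzygy bundles whose range is quadratic rather than linear (Section 2). It is proved by a Bochner formula in the style of Garland \cite{Ga}; for the Laplacian attached to the quadratic Veronese embedding see \cite{DW}. For quadrics the formula stops giving vanishing exactly when a new corank appears in the linear system. In Section 4 we compute the infinitesimal invariants of the linear sections. In Section 5 we use the equality case of the Bochner formula to show that these invariants form a basis, and we prove that the coordinates of a cycle class in this basis are constant.

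\medskip
{\bf Notation and conventions.} Singular cohomology has rational coefficients unless others are indicated. We write $V=H^0(\P,\OO(1))$, with basis $x_1,\dots,x_N$, and $S=\bigoplus S_a=\Sym V$. The Schur functor of a partition $\nu$ is $\mathbb S_\nu$, and $\P_T=\P\times T$.

\section{A vanishing theorem for syzygy bundles}

For $e\ge1$ let $C_e$ be the complex of graded $S$--modules
$$
S_e\otimes S\to S(e),
$$
placed in cohomological degrees $0$ and $1$. Its sheafification resolves the syzygy bundle of $\OO_\P(e)$. In this section $\bd=(d_1,\dots,d_v)$ is an arbitrary sequence of positive integers and $C_\bd=C_{d_1}\otimes_S\dots\otimes_SC_{d_v}$. Writing $d_J=\sum_{j\in J}d_j$, the part of $C^s_\bd$ of internal degree $b$ is
$$
\bigoplus_{|J|=s}\Big(\bigotimes_{j\notin J}S_{d_j}\Big)\otimes S_{b+d_J}.
$$

\begin{defn}\label{def:adm}
A triple of integers $(k,c,a)$ with $c\ge1$ is {\em $d$--admissible} if $k<0$ or if one of the following conditions holds:
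\begin{enumerate}
\item[(i)] $k<s(a-s(d-1))$ for some integer $1\le s\le c$;
\item[(ii)] $a\ge d$, \ $d(d-1)k<a(a-1)$ and $dk<ac$.
\end{enumerate}
\end{defn}

A triple remains admissible if we decrease $k$ or increase $c$ or $a$.

\begin{thm}\label{thm:van}
Suppose that $(k,c,a)$ is $d$--admissible and that $d_j\ge d$ for all $j$. Then $H^s(C_\bd)_b=0$ whenever $s\ge c$, $b+sd\ge a$ and $v\le s+k$.
\end{thm}

Condition (i) with $s=1$ reads $k\le a-d$, which is the bound in Green's theorem.

\subsection{Equal degrees}

The symmetric group $\mathfrak S_v$ acts on $C_e^{\otimes v}$, with the Koszul sign rule.

\begin{prop}\label{prop:bochner}
Let $e,s\ge1$. Suppose that $a=b+se\ge e$, $k=v-s\ge0$ and $ek<as$. Put $\theta=\frac{e(e-1)}{a(a-1)}$ if $e\ge2$, and $\theta=0$ if $e=1$.
\begin{enumerate}
\item[a)] If $k\theta<1$, then $H^s(C_e^{\otimes v})_b=0$.
\item[b)] If $k\theta=1$, then $\mathfrak S_v$ acts on $H^s(C_e^{\otimes v})_b$ by the sign character.
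\end{enumerate}
\end{prop}

\begin{proof}
Choose a hermitian metric on $V$ and identify $S_i$ with the symmetric tensors in $V^{\otimes i}$. Multiplication $\pi:S_e\otimes S_i\to S_{e+i}$ is then an orthogonal projection, and $\pi^*$ is the inclusion.

Let $R$ be the endomorphism of $S_e\otimes S_a$ obtained by including this space in $S_e\otimes S_e\otimes S_{a-e}$, exchanging the first two factors, and projecting back. It is self-adjoint and $GL(V)$--equivariant, so it acts by a scalar $\theta_l$ on each summand of
$$
S_e\otimes S_a=\bigoplus_{l=0}^e\mathbb S_{(a+e-l,l)}V.
$$
If $g(x',x)$ has bidegree $(e,a)$, then $\binom aeRg$ is the coefficient of $t^e$ in $g(x,x+tx')$. Taking $g=(x'_1x_2-x'_2x_1)^l(x'_1)^{e-l}x_1^{a-l}$ we find
$$
\theta_l=(-1)^l\binom el\Big/\binom al .
$$
As $a\ge e$, the numbers $|\theta_l|$ are non-increasing. Hence
\begin{equation}\label{eq:R}
R\ge-e/a,\qquad R\le\theta\ \text{ on }\ker\pi .
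\end{equation}

Every cohomology class has a representative $\phi=(\phi_J)_{|J|=s}$ with $\partial\phi=\partial^*\phi=0$. For $|L|=s+1$ and $j\in L$ put
$$
\psi_{L,j}=\epsilon(j,L)\phi_{L\setminus j},\qquad\epsilon(j,L)=(-1)^{\#\{i\in L:\,i<j\}}.
$$
We regard all the $\psi_{L,j}$ as elements of $(\bigotimes_{i\notin L}S_e)\otimes S_e\otimes S_a$, by moving the $j$-th factor to the middle position. The operators $\pi$ and $R$ act on the last two factors. Write $\psi_{L,j}=\bar\psi_L+\psi^\circ_{L,j}$ with $\sum_j\psi^\circ_{L,j}=0$. The equation $\partial\phi=0$ says that $\pi\bar\psi_L=0$. Put
$$
\Sigma'=(s+1)\sum_L|\bar\psi_L|^2,\qquad\Sigma''=\sum_{L,j}|\psi^\circ_{L,j}|^2 .
$$
Every $J$ is contained in $k$ sets $L$, so $\Sigma'+\Sigma''=k|\phi|^2$.

We have $(\partial^*\phi)_I=\sum_{i\notin I}\epsilon(i,I\cup i)\pi_i^*\phi_{I\cup i}$, where $\pi_i^*$ creates the $i$-th factor. In $|\partial^*\phi|^2$ the diagonal terms add up to $s|\phi|^2$. For $L=I\cup\{i,j\}$ we have $\epsilon(i,I\cup i)\epsilon(j,I\cup j)=-\epsilon(i,L)\epsilon(j,L)$, so the corresponding cross term is $-\langle R\psi_{L,j},\psi_{L,i}\rangle$. Thus $\partial^*\phi=0$ and (\ref{eq:R}) give
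\begin{align*}
s|\phi|^2&=\sum_L\sum_{i\ne j}\langle R\psi_{L,j},\psi_{L,i}\rangle\\
&=\sum_L\Big(s(s+1)\langle R\bar\psi_L,\bar\psi_L\rangle-\sum_j\langle R\psi^\circ_{L,j},\psi^\circ_{L,j}\rangle\Big)\le s\theta\,\Sigma'+\frac ea\Sigma''.
\end{align*}
If $k=0$ this shows that $\phi=0$. Otherwise we obtain
$$
s(1-k\theta)\Sigma'+(s-ek/a)\Sigma''\le0,
$$
which proves a).

In case b) we get $\Sigma''=0$, so $\psi_{L,j}$ does not depend on $j$. With the Koszul signs, this means that $\tau\cdot\phi_J=-\phi_{\tau J}$ for every transposition $\tau=(ij)$ such that $J$ contains exactly one of $i,j$. Suppose that $J$ contains both or neither. Since $0<s<v$, there is an index $l$ on the other side of $J$. The previous rule applies to each of the three factors of $(ij)=(jl)(ij)(il)$ in turn, and gives $(ij)\cdot\phi_J=-\phi_J$. Hence $\phi$ is anti-invariant.
\end{proof}

\subsection{Arbitrary degrees}

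\begin{lem}\label{lem:raise}
Fix $k$ and $e,c,a\ge1$. Suppose that $H^s(C_\bd)_b=0$ for all $s\ge c$, $b+se\ge a$, $v\le s+k$ when all the $d_j$ are equal to $e$. Then the same holds when all $d_j\ge e$.
\end{lem}

\begin{proof}
We use induction on $\sum d_j$. Suppose that $d_1=g+1>e$, and write $C_\bd=C_{g+1}\otimes C'$. The maps $V\otimes S_g\otimes S\to V\otimes S(g)\to S(g+1)$ give a distinguished triangle
$$
V\otimes C_g\to D\to C_1(g)\to,
$$
where $D$ is the two-term complex defined by their composition. The complex $C_{g+1}$ is a direct summand of $D$, and $H^s(C_g\otimes C')_b=0$ by induction. It remains to prove that $H^s(C_1(g)\otimes C')_b=0$.

The module $H^0(C_1(g))$ has a Koszul resolution with $\bw^{u+2}V\otimes S(g-1-u)$ in homological degree $u\ge0$. Its terms contribute copies of $H^{s+u}(C')_{b+g-1-u}$. These vanish by induction, because
$$
b+g-1-u+(s+u)e\ge b+se.
$$
The module $H^1(C_1(g))$ is the twisted residue field $\C(g+1)$. It contributes $H^{s-1}(\C(g+1)\otimes_SC')_b$, which is zero unless $b+d_1+d_J=0$ for some $J$ with $|J|=s-1$. This cannot happen, as $b+d_1+d_J\ge b+se\ge1$.
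\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
If $k<0$ then $v<s$ and there is nothing to prove. In case (ii), apply Proposition \ref{prop:bochner} a) and Lemma \ref{lem:raise} with $e=d$.

Suppose that $k\ge0$ and that (i) holds with $s=s_0$. Put $a'=a-s_0(d-1)$, so that $a'\ge1$ and $k<a's_0$. Proposition \ref{prop:bochner} a) and Lemma \ref{lem:raise} with $e=1$ show that $H^{s_0}(C_\bd)_b=0$ if $v\le s_0+k$ and $b+s_0\ge a'$. The last inequality is equivalent to $b+s_0d\ge a$. This is the assertion for $s=s_0$. We extend it to all $s\ge s_0$ by induction on $v$, the case $v=0$ being trivial. Write $C_\bd=C_{d_1}\otimes C'$. For $s>s_0$, both outer terms of the exact sequence
$$
H^{s-1}(C')_{b+d_1}\to H^s(C_\bd)_b\to S_{d_1}\otimes H^s(C')_b
$$
vanish by induction.
\end{proof}

\section{The connectivity theorem}

We return to the degrees $d_0\ge\dots\ge d_r=d$ and put $E=\bigoplus\OO_\P(d_i)$. Given $c\ge1$, define
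$$
a_j=d_j+\dots+d_r+(c+j)d-N\qquad(0\le j\le r+1).
$$
Note that $a_j\ge a_r=a_{r+1}=(c+r+1)d-N$. We shall use the following hypothesis:
\begin{equation}\label{eq:hyp}
(k-j,\,c+j,\,a_j)\ \text{ is $d$--admissible for }0\le j\le r+1.
\end{equation}
It holds in particular if $(k,c,(c+r+1)d-N)$ is $d$--admissible.

\begin{thm}\label{thm:conn}
Suppose that (\ref{eq:hyp}) holds and that $k\le m-2c+1$. Then for every smooth morphism $T\to B$ we have $H^i(\P_T,\XX_T)=0$ for $i\le m+k+1$. In particular $H^j(T,\V)=0$ for $j\le k$.
\end{thm}

Fix $t\in T$. Let $X$ be the fibre over $t$, let $\Theta$ be the tangent space of $T$ at $t$, and put
$$
\TT=T_{\XX_T}|_X,\qquad\MM=\ker(\Theta\otimes\OO_\P\to E).
$$
The map $\Theta\to H^0(\P,E)$ is surjective, and there is an exact sequence
\begin{equation}\label{eq:T}
0\to\MM|_X\to\TT\to T_\P|_X\to0.
\end{equation}
The bundle $\bw^v\MM$ has the right resolution
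\begin{equation}\label{eq:res}
\bw^v\Theta\otimes\OO_\P\to\bw^{v-1}\Theta\otimes E\to\dots\to\Sym^vE.
\end{equation}

\begin{prop}\label{prop:coh}
The restriction map
$$
H^q(\P,\Omega^n_{\P_T}|_\P)\to H^q(X,\Omega^n_{\XX_T}|_X)
$$
is injective for $q\le m$. If (\ref{eq:hyp}) holds, it is bijective for $q\le m-c$ and $n+q\le m+k$.
\end{prop}

\begin{proof}
The source is $h^q\otimes\bw^{n-q}\Theta^*$. Multiplication by $h^{m-q}$, followed by the projection $\Omega_{\XX_T}^{n-q+m}|_X\to\Omega^m_X\otimes\bw^{n-q}\Theta^*$ and integration over $X$, gives a left inverse up to a nonzero constant. For the second assertion it is therefore enough to bound the dimension of the target by $\dim\bw^{n-q}\Theta$.

By (\ref{eq:T}), $\Omega^n_{\XX_T}|_X$ has a filtration with graded pieces $\Omega^u_\P\otimes\bw^v\MM^*|_X$, where $u+v=n$. The $q$-th cohomology of such a piece is dual to
$$
H^{m-q}(X,\bw^uT_\P\otimes\bw^v\MM\otimes K_X).
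$$
The Koszul resolution of $K_X$ has $\bw^{r+1-j}E\otimes\OO(-N)$ in homological degree $j$. The Euler resolution of $\bw^uT_\P$ has $\bw^{u-w}V^*\otimes\OO(u-w)$ in homological degree $w$, for $0\le w\le u$. So our group is the abutment of a spectral sequence whose terms are copies of
\begin{equation}\label{eq:terms}
H^s(\P,\bw^v\MM(b)),\qquad s=m-q+j+w,\quad b=d_I+u-w-N,
\end{equation}
where $I\subset\{0,\dots,r\}$ has $r+1-j$ elements. We have
\begin{equation}\label{eq:ineq}
s\ge c+j,\qquad b+sd\ge a_j,\qquad v-s\le k-j-u-w.
\end{equation}

The complex (\ref{eq:res}) is the sheafification of the $v$-th exterior power of $\Theta\otimes S\to\bigoplus S(d_i)$. This two-term complex is the direct sum of the $C_{d_i}$ and a free module in degree $0$. Its exterior power is thus a direct summand of a sum of complexes $C_\bd$ with at most $v$ factors, all of degree at least $d$. By (\ref{eq:ineq}) and Theorem \ref{thm:van}, the global sections of the $b$-th twist of (\ref{eq:res}) have no cohomology in degree $s$.

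If $b>-N$, the terms of this twist have no higher cohomology, so (\ref{eq:terms}) vanishes. Otherwise $b=-N$, $j=r+1$ and $w=u$, and the only higher cohomology group of a term is $H^{N-1}(\bw^v\Theta\otimes\OO(-N))$. In this case (\ref{eq:terms}) vanishes unless $s=N-1$, that is, $u=q$. The remaining group occurs once and has dimension at most $\dim\bw^{n-q}\Theta$.
\end{proof}

Let $\Omega^\bullet_{\rm rel}$ be the kernel of $\Omega^\bullet_{\P_T}\to\Omega^\bullet_{\XX_T}$.

\begin{cor}\label{cor:rel}
If (\ref{eq:hyp}) holds, then $\Hyp^i(\P_T,\Omega^{\ge p}_{\rm rel})=0$ for $i\le m+k+1$ and $i-p\le m-c+1$.
\end{cor}

\begin{proof}
The sheaves $\Omega^n_{\rm rel}$ are flat over $T$. By Proposition \ref{prop:coh} their restrictions to the fibres have no $H^q$ if $q\le m-c+1$ and $n+q\le m+k+1$. Hence the $q$-th direct image of $\Omega^n_{\rm rel}$ on $T$ vanishes in this range. The result follows from the hypercohomology and Leray spectral sequences.
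\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
We follow Nori; cf. \cite[8.1]{Vo3}. Let $i\le m+k+1$ and $p=\lfloor i/2\rfloor$. Then $i-p\le m-c+1$. The subspace $F^pH^i(\P_T,\XX_T;\C)$ is contained in the image of $\Hyp^i(\P_T,\Omega^{\ge p}_{\rm rel})$, so it is zero. As $\P_T$ and $\XX_T$ are smooth, $H^i(\P_T,\XX_T)$ has weights at least $i-1$. By Hodge symmetry, a nonzero mixed Hodge structure with these weights has $F^p\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $s=\lceil\sqrt{\ell/(d+1)}\rceil$, $c=(m-\ell)/2+2s$ and $k=m-2c+1=\ell+1-4s$. Then $a=(c+r+1)d-N\ge2sd$, so
$$
s(a-s(d-1))\ge s^2(d+1)\ge\ell>k.
$$
Hence $(k,c,a)$ is $d$--admissible and Theorem \ref{thm:conn} applies.
\end{proof}

\begin{rmk}\label{rmk:GHC}
Suppose that the degrees are equal and that the generalised Hodge conjecture holds for $H^m_{\rm var}(X)$, with $X$ very general. Spreading out a desingularised support gives an \'etale morphism $T_0\to B$ and a smooth projective morphism $g:T\to T_0$ such that $\V$ is a direct summand of $R^\ell g_*\Q$. As $\V$ is self-dual, the degeneration of the Leray spectral sequence gives $H^\ell(T,\V)\ne0$.
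\end{rmk}

\section{Linear sections}

From now on $X$ is defined by quadrics $Q_0,\dots,Q_r$. We consider cycles of dimension $c\ge1$ and put
$$
p=m-c,\qquad a=2c-\iota,\qquad k=m-2c=p-c=r-a.
$$
We assume that $a,k\ge0$. Note that $a_j=a$ for all $j$, that $K_X=\OO_X(-\iota)$ and that $N=2p+2+a$.

Let $Y$ be the span of new variables $y_0,\dots,y_r$. Put $A=\Sym Y\otimes S$ and $A_{i,j}=\Sym^iY\otimes S_j$. We identify a point of $B$ with $F=\sum y_iQ_i\in A_{1,2}$, and we write $Q_\lambda=\sum\lambda_iQ_i$. The image of $\tau\in\Theta$ in $A_{1,2}$ is denoted by $\dot F=\sum y_i\dot Q_i$.

\subsection{Infinitesimal invariants}

A family of cycles $\ZZ$ has a class in $\Hyp^{2p}(\XX_T,\Omega^{\ge p})$. Its image in $H^p(\XX_T,\Omega^p)$ is denoted by $\delta\ZZ$, and we use the same symbol for the restriction to
$$
D_t=H^p(X,\Omega^p_{\XX_T}|_X).
$$
By strictness of the Hodge filtration, we have the following criterion. If the cohomology class of a complex linear combination $\ZZ$ of families comes from $\P_T$, then $\delta\ZZ\in\C h^p\subset D_t$ for all $t$.

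Let $\Kos(\Theta)=\bw^\bullet\Theta\otimes A$ be the Koszul algebra with differential $\tau\mapsto\dot F$. We write $H_j(\Theta)_{c',a'}$ for its homology at $\bw^j\Theta\otimes A_{c',a'}$. By (\ref{eq:res}) we have $H_j(\Theta)_{c,a}=H^c(\P,\bw^{c+j}\MM(-\iota))$. Restriction to $X$ gives
$$
\rho:H_j(\Theta)_{c,a}\to H^c(X,\bw^{c+j}\TT\otimes K_X)=H^p(X,\Omega^{c+j}_{\XX_T}|_X)^*.
$$
For $j=k$ the target is $D_t^*$. The maps $\rho$ have two properties that we shall use. They commute up to sign with contraction by $\xi\in\Theta^*$, since contraction acts on the complexes (\ref{eq:res}). Their image annihilates all multiples of $h$, since $\Omega^1_\P$ annihilates $\MM$.

\subsection{The invariant of a linear section}

Suppose that $a(a+1)/2\le r$. Let $I\subset B\times\P^r$ be the variety of pairs $(F,\lambda)$ such that $Q_\lambda$ has corank $a$. It is smooth and irreducible. If $K\subset V^*$ is the kernel of $Q_\lambda$, the tangent space of $I$ is defined by the condition $(\dot Q_\lambda+Q_{\dot\lambda})|_K=0$. Hence $I\to B$ is smooth at the points where
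\begin{equation}\label{eq:span}
Q_0|_K,\dots,Q_r|_K\ \text{ span }\Sym^2K^*.
\end{equation}
Let $I'$ be the variety of triples $(F,\lambda,\Lambda)$ such that (\ref{eq:span}) holds, $\Lambda\cong\P^{c+r}$ is contained in the quadric $Q_\lambda$, and $Z=\Lambda\cap X$ is smooth of dimension $c$. It is open in an orthogonal Grassmann bundle over $I$, so it is smooth over $I$ and over $B$. To see that it is non-empty, fix $Q_0$ and $\Lambda$ and take $Q_1,\dots,Q_r$ general. These quadrics have no common zero on the vertex of $Q_0$ because $r\ge a$, so Bertini's theorem applies.

Let $T\to I'$ be a morphism such that $T\to I$ is smooth, and let $\ZZ\subset\XX_T$ be the resulting family of linear sections. At the point $t$, choose coordinates such that $\lambda=(1,0,\dots,0)$, and choose a basis $u_0,\dots,u_p$, $w_0,\dots,w_p$, $z_1,\dots,z_a$ of $V$ such that
$$
Q_0=\sum u_iw_i,\qquad\Lambda=\{w=0\},\qquad K=\{u=w=0\}.
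$$
A tangent vector $\tau\in\Theta$ moves $\lambda$ to $(1,\varepsilon\dot\lambda_1,\dots,\varepsilon\dot\lambda_r)$ and $\Lambda$ to $\{w_i=\varepsilon l_i(u,z)\}$, where
\begin{equation}\label{eq:move}
\Big(\dot Q_0+\sum_{j=1}^r\dot\lambda_jQ_j\Big)\Big|_\Lambda+\sum_{i=0}^pu_il_i=0.
\end{equation}
Let $G_K$ be the Koszul algebra over $\C[z]$ with generators $\beta_1,\dots,\beta_r$ and $\partial\beta_j=Q_j|_K$. We grade it by giving weight $1$ to linear forms and weight $2$ to the $\beta_j$. By (\ref{eq:move}) there is a morphism of differential algebras
$$
\varphi_\lambda:\Kos(\Theta)\to G_K,\qquad y\mapsto\lambda,\quad u,w\mapsto0,\quad\tau\mapsto-\sum\dot\lambda_j\beta_j.
$$

\begin{prop}\label{prop:inv}
The weight $a+2k$ part of $H_k(G_K)$ is one-dimensional. Under a suitable identification of this space with $\C$,
$$
\langle\delta\ZZ,\rho(\omega)\rangle=\varphi_\lambda(\omega)\qquad\text{for all }\omega\in H_k(\Theta)_{c,a}.
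$$
This functional is nonzero. In particular $\ZZ$ is not ambient.
\end{prop}

\begin{proof}
By the construction of the cycle class in Hodge cohomology, $\delta\ZZ$ is Serre dual to the map
$$
H^c(X,\bw^p\TT\otimes K_X)\to H^c(Z,\bw^pN_{Z/X}\otimes K_X)=H^c(Z,K_Z)=\C
$$
induced by $\TT|_Z\to N_{\ZZ/\XX_T}|_Z=N_{Z/X}$. Since $X$ is smooth it does not meet the vertex of $Q_0$, and $N_{Z/X}$ is the restriction of the normal bundle of $\Lambda$ in $Q_0$. Thus
$$
N_{Z/X}=\ker\big((u_0,\dots,u_p):\OO_Z(1)^{p+1}\to\OO_Z(2)\big).
$$
The map $\MM|_Z\to N_{Z/X}$ is induced by the morphism of two-term complexes
\begin{equation}\label{eq:two}
[\Theta\otimes\OO_Z\to E|_Z]\to[\OO_Z(1)^{p+1}\to\OO_Z(2)]
\end{equation}
given by $\tau\mapsto(-l_i)$ and by evaluation at $\lambda$.

Let $G$ be the Koszul algebra over $\C[u,z]$ with generators $\alpha_0,\dots,\alpha_p$ of weight $1$ and $\beta_1,\dots,\beta_r$ of weight $2$, where $\partial\alpha_i=u_i$ and $\partial\beta_j=Q_j|_\Lambda$. Setting $u=\alpha=0$ defines a quasi-isomorphism $G\to G_K$. By (\ref{eq:move}), $\varphi_\lambda$ lifts to a morphism of differential algebras
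$$
\Phi:\Kos(\Theta)\to G,\qquad y\mapsto\lambda,\quad w\mapsto0,\quad\tau\mapsto-\sum l_i\alpha_i-\sum\dot\lambda_j\beta_j .
$$
Let $G'\subset G$ be the subcomplex of terms that involve at most $p$ of the $\alpha_i$. Sheafify $G'$ on $\Lambda$ in weight $2p-\iota=a+2k$, and place homological degree $j$ in cohomological degree $p-j$. The result is the tensor product of the Koszul resolution of $\OO_Z$ with
$$
\bw^p[\OO_\Lambda(1)^{p+1}\to\OO_\Lambda(2)]\otimes\OO(-\iota).
$$
It is therefore quasi-isomorphic to $\bw^pN_{Z/X}(-\iota)=K_Z$. The morphism from the twisted resolution (\ref{eq:res}) of $\bw^p\MM(-\iota)$ to this complex defined by $\Phi$ lifts the $p$-th exterior power of (\ref{eq:two}).

The line bundles $\OO_\Lambda(n)$ that occur in this complex satisfy $n\ge p-\iota-2r=-\dim\Lambda$. Hence they have no higher cohomology, and $H^c(Z,K_Z)=H_k(G')_{a+2k}$. The complexes $G'$ and $G$ agree in homological degrees at most $p$, and $k<p$. So
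$$
H^c(Z,K_Z)=H_k(G)_{a+2k}=H_k(G_K)_{a+2k},
$$
and the first two assertions follow.

As $T\to I$ is smooth, for each $1\le j\le r$ there is a vector $\tau_j\in\Theta$ with $\dot F=y_0\cdot Q_j|_K(z)$, $\dot\lambda_j=-1$ and $\dot\lambda_i=0$ for $i\ne j$. Then $\varphi_\lambda(\tau_j)=\beta_j$ and $\partial\tau_j=y_0\,\partial\beta_j$. Let $\sum_{|J|=k}g_J(z)\beta_J$ be a cycle that generates $H_k(G_K)_{a+2k}$. It is the image of the cycle $y_0^c\sum g_J(z)\tau_J\in\bw^k\Theta\otimes A_{c,a}$. Hence the functional is nonzero, and $\delta\ZZ\notin\C h^p$ at every point of $T$.
\end{proof}

\begin{proof}[Proof of Theorem B a)]
The inequalities $\iota/2\le c\le(\iota+\kappa)/2$ say that $0\le a\le\kappa$. As $r\ge3$ we have $\iota\ge\kappa\ge1$, hence $c\ge1$, and Proposition \ref{prop:inv} gives a non-ambient family.

If $a=\kappa+2$, then $r<a(a+1)/2$ and $c=(\iota+a)/2\ge a-1$. Hence $2k<a(a-1)\le ac$, and $(k,c,a)$ is $2$--admissible. The same is then true for all larger values of $c$. By Theorem \ref{thm:conn} we have $H^k(T,\V)=0$ (trivially so if $k<0$), and every family is ambient.
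\end{proof}

\section{Finitely many quadrics of maximal corank}

In this section we assume the hypotheses of Theorem B b). In the notation of Section 4 they read
$$
a=\kappa\ge2,\qquad r=\frac{a(a+1)}2,\qquad k=\frac{a(a-1)}2,\qquad c\ge a.
$$
The triples $(k-1,c,a)$ and $(k,c+1,a+2)$ are $2$--admissible.

Now $\dim I=\dim B$. There is a dense open subset $B^\circ\subset B$ over which the linear system contains no quadric of corank greater than $a$, and over which $I$ is finite \'etale of degree $\mu$ and lies in the image of $I'$. We call an irreducible variety $T$, smooth over $B^\circ$, {\em split} if the $\mu$ points $\lambda$ are given by morphisms $T\to I$ and lifts of these morphisms to $I'$ have been chosen. Every point of $B^\circ$ has a split \'etale neighbourhood. Over a split base we have $\mu$ families of linear sections $\ZZ_\lambda$.

\subsection{The space of infinitesimal invariants}

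The forms $Q_1|_K,\dots,Q_r|_K$ of Section 4.2 are now a basis of $\Sym^2K^*$. So $G_K$ is the Koszul algebra $\bw^\bullet(\Sym^2K^*)\otimes\Sym K^*$, and (\ref{eq:move}) shows that
\begin{equation}\label{eq:phi}
\varphi_\lambda(\tau)=\dot Q_\lambda|_K .
\end{equation}
Here and below we fix a representative in $\C^{r+1}$ of each point $\lambda$.

\begin{prop}\label{prop:basis}
Let $T$ be split and $t\in T$.
\begin{enumerate}
\item[a)] The map $(\varphi_\lambda)_\lambda:H_k(\Theta)_{c',a}\to\C^\mu$ is surjective for all $c'\ge0$.
\item[b)] The classes $h^p$ and $\delta\ZZ_\lambda$ form a basis of $D_t$.
\end{enumerate}
\end{prop}

\begin{proof}
{\em Step 1.} Let $U_j(V)$ be the homology of the Koszul algebra $\bw^\bullet S_2\otimes S$ at $\bw^kS_2\otimes S_j$. By \cite{JPW,RR}, it is the direct sum of the $\mathbb S_\nu V$, where $\nu$ runs over the self-conjugate partitions of $2k+j$ with $j$ diagonal boxes. Let $\nu=(a^a)$ be the square partition, and let $\nu^-$ be obtained by removing its corner. Since $2k+a=a^2$, we have
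$$
U_a(V)=\mathbb S_\nu V,\qquad U_{a-1}(V)\supset\mathbb S_{\nu^-}V.
$$
We claim that multiplication $V\otimes\mathbb S_{\nu^-}V\to\mathbb S_\nu V$ is nonzero, so that it is the Pieri map up to a scalar. By functoriality we may assume that $\dim V=a$. Then the $k+a$ elements of a basis of $S_2$ generate the ideal $S_{\ge2}$, of grade $a$. The $k$-th Koszul homology is therefore $\Ext^a_S(S/S_{\ge2},S)$. This is the dual of $S/S_{\ge2}$ up to a twist, and the multiplication in question is the pairing $V\otimes V^*\to\C$.

\smallskip
{\em Step 2.} Sending the generator $y_iq\in A_{1,2}$ to $y_i\otimes q$ defines an $A$--linear morphism of complexes
$$
\bw^\bullet A_{1,2}\otimes A\to\Sym Y\otimes(\bw^\bullet S_2\otimes S).
$$
It is $GL(Y)$--equivariant. In total degree $n$ with respect to $Y$, it maps the $\Sym^nY$--isotypic part of the source isomorphically onto the terms of homological degree at most $n$ of the target. This can be checked on the weight space of $y_0^n$. As $\Theta\to A_{1,2}$ is surjective, we get surjective maps
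$$
\chi:H_k(\Theta)_{c',j}\to\Sym^{k+c'}Y\otimes U_j(V)\qquad(c'\ge0).
$$
We claim that $\chi$ is bijective for $(c',j)=(c,a)$. By Theorem \ref{thm:van}, $H_i(A_{1,2})_{c,a}=0$ for $i<k$. Hence the kernel of $\Theta\to A_{1,2}$ does not contribute, and
$$
H_k(\Theta)_{c,a}=H^c\big(\bw^p(Y\otimes C_2)\big)_{-\iota}=\big(Y^{\otimes p}\otimes H^c(C_2^{\otimes p})_{-\iota}\big)^{\rm sgn}.
$$
Since $2k=a(a-1)<ac$, Proposition \ref{prop:bochner} b) shows that this space is $\Sym^pY$--isotypic. The claim follows.

\smallskip
{\em Step 3.} The partial derivatives $\partial F/\partial x_i\in Y\otimes V$ define a map $V^*\otimes\OO(-1)\to V\otimes\OO$ on $\P^r$. Let $L_\bullet$ be its Schur complex for the partition $\nu$ \cite{ABW}. The term $L_j$ is a sum of copies of $\OO(-j)$, for $0\le j\le a^2$, and the first differential is
$$
V^*\otimes\mathbb S_{\nu^-}V\otimes\OO(-1)\to V\otimes\mathbb S_{\nu^-}V\otimes\OO\to\mathbb S_\nu V\otimes\OO.
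$$
At a quadric of corank $j$, the homology of the fibre of $L_\bullet$ is obtained by applying $\mathbb S_\nu$ to a super vector space of dimension $(j|j)$. By the hook theorem \cite{BR} it vanishes if $\nu_{j+1}>j$, that is, if $j<a$. Near a point $\lambda$ of corank $a$, the two-term complex is homotopy equivalent to one given by a symmetric $a\times a$ matrix. By (\ref{eq:span}) the entries of this matrix generate the maximal ideal, and $\HH_0(L_\bullet)$ is the quotient of $\OO$ by these entries.

Thus the homology of $L_\bullet$ has finite support, and $\HH_0(L_\bullet)$ is the sum of the $\mu$ one-dimensional skyscraper sheaves $\mathbb S_\nu K^*$. For $n\ge k=a^2-r$ the sheaves $L_j(n)$ have no higher cohomology. We obtain an exact sequence
\begin{equation}\label{eq:schur}
\Sym^{n-1}Y\otimes V^*\otimes\mathbb S_{\nu^-}V\to\Sym^nY\otimes\mathbb S_\nu V\to\C^\mu\to0\qquad(n\ge k).
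\end{equation}
By (\ref{eq:phi}), the composition of $\chi$ with the map to $\C^\mu$ is $(\varphi_\lambda)_\lambda$. This proves a). Together with Proposition \ref{prop:inv}, it shows that the classes in b) are linearly independent.

\smallskip
{\em Step 4.} It remains to show that $\dim D_t\le\mu+1$. Repeat the proof of Proposition \ref{prop:coh} with $n=q=p$. As $(k-1,c,a)$ is admissible, (\ref{eq:ineq}) shows that the groups (\ref{eq:terms}) with $u+j\ge1$ vanish, except for one group of dimension at most one with $u=p$. Hence the kernel of $D_t\to H^p(X,\bw^p\MM^*)$ has dimension at most one, and
$$
H^c(\P,\bw^p\MM(-\iota))\to H^c(X,\bw^p\MM\otimes K_X)
$$
is surjective. It follows that $\dim D_t\le1+\dim\rho(H_k(\Theta)_{c,a})$.

Let $\NN$ be the kernel of the surjection $(\Theta\otimes\OO_\P)\oplus(V^*\otimes\OO_\P(1))\to E$ whose second component is the Jacobian matrix. The inclusion $\MM|_X\to\TT$ factors through $\NN|_X$. The analogue of (\ref{eq:res}) for $\NN$ comes from the Koszul algebra obtained from $\Kos(\Theta)$ by adjoining generators with differentials $\partial F/\partial x_i$. So $\rho$ factors through the homology of this algebra. In particular it annihilates
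$$
\sum_i\frac{\partial F}{\partial x_i}\cdot H_k(\Theta)_{c-1,a-1}.
$$
By Steps 1 and 2, the isomorphism $\chi$ identifies this subspace with one that contains the image of the first map in (\ref{eq:schur}) for $n=p$. Hence $\rho$ has rank at most $\mu$.
\end{proof}

\subsection{Constancy of the coefficients}

\begin{prop}\label{prop:symbol}
Let $T$ be split and $t\in T$. Suppose that $\xi_0,\xi_\lambda\in\Theta^*$ satisfy
$$
\xi_0\wedge h^p+\sum_\lambda\xi_\lambda\wedge\delta\ZZ_\lambda=0\quad\text{in }H^p(X,\Omega^{p+1}_{\XX_T}|_X).
$$
Then $\xi_0=0$ and $\xi_\lambda=0$ for all $\lambda$.
\end{prop}

\begin{proof}
Let $\tau\in\Theta$ be such that $\dot F$ is a linear combination of the $x_i\,\partial F/\partial x_j$ and the $y_iQ_j$. Adding a linear vector field on $\P$, we can lift $\tau$ to a global section of $\TT$. Contraction with this section sends $D_t$ to $H^p(X,\Omega^{p-1}_{\XX_T}|_X)$. This group is zero by Proposition \ref{prop:coh}, applied with $k-1$ in place of $k$. Contracting the given relation we therefore find
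$$
\xi_0(\tau)h^p+\sum\xi_\lambda(\tau)\,\delta\ZZ_\lambda=0.
$$
By Proposition \ref{prop:basis} b), $\xi_\lambda(\tau)=0$. In particular the $\xi_\lambda$ descend to linear forms on $A_{1,2}$.

Next let $q\in S_2$, and let $\tau',\tau''\in\Theta$ be lifts of $y_iq$ and $y_jq$. Then $\eta=y_j\tau'-y_i\tau''$ is a cycle of $\Kos(\Theta)$, and $\varphi_\lambda(\eta)=0$ for all $\lambda$ by (\ref{eq:phi}). Take a cycle $\omega\in\bw^k\Theta\otimes A_{c-1,a}$ and pair the given relation with $\rho(\eta\wedge\omega)$. By Proposition \ref{prop:inv} and the two properties of $\rho$ we get
$$
0=\sum_\lambda\varphi_\lambda\big(\xi_\lambda\ctr(\eta\wedge\omega)\big)=\sum_\lambda\xi_\lambda\big((\lambda_jy_i-\lambda_iy_j)q\big)\,\varphi_\lambda(\omega).
$$
Proposition \ref{prop:basis} a) with $c'=c-1$ shows that $\xi_\lambda((\lambda_jy_i-\lambda_iy_j)q)=0$. Hence $\xi_\lambda(\dot F)$ depends only on $\dot Q_\lambda\in S_2$.

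By the first part of the proof, the resulting linear form on $S_2$ vanishes on the $Q_j$ and on the $x_i\,\partial Q_\lambda/\partial x_j$. The latter span the quadrics that vanish on $K$. By (\ref{eq:span}) all these quadrics together span $S_2$, so $\xi_\lambda=0$. Finally $\xi_0=0$ by the injectivity statement in Proposition \ref{prop:coh}.
\end{proof}

The following result is Theorem B b).

\begin{thm}\label{thm:main}
Let $T$ be split and let $\ZZ\in\CH^p(\XX_T)_\Q$. There are unique rational numbers $g_\lambda$ such that $\ZZ-\sum g_\lambda\ZZ_\lambda$ is ambient.
\end{thm}

\begin{proof}
By Proposition \ref{prop:basis} and the criterion of Section 4.1, the classes $[\ZZ_\lambda]$ are linearly independent over $\C$ modulo $H^{2p}(\P_T,\C)$. This remains true when $T$ is shrunk, which gives uniqueness.

Shrink $T$ so that it is affine and so that all the sheaves $R^qf_*\Omega^n_{\XX_T}$ are locally free and commute with base change. By Proposition \ref{prop:basis} there are regular functions $g_0,g_\lambda$ on $T$ such that
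$$
\delta\ZZ=g_0h^p+\sum g_\lambda\,\delta\ZZ_\lambda\quad\text{in }H^p(\XX_T,\Omega^p).
$$
Cycle classes lift to $\Hyp^{2p}(\XX_T,\Omega^{\ge p})$, so they are annihilated by the exterior derivative $H^p(\XX_T,\Omega^p)\to H^p(\XX_T,\Omega^{p+1})$. Therefore
$$
dg_0\wedge h^p+\sum dg_\lambda\wedge\delta\ZZ_\lambda=0.
$$
By Proposition \ref{prop:symbol} the functions $g_0,g_\lambda$ are constant.

The class $[\ZZ]-g_0h^p-\sum g_\lambda[\ZZ_\lambda]$ now comes from $\Hyp^{2p}(\XX_T,\Omega^{\ge p+1})$. Corollary \ref{cor:rel}, applied to the admissible triple $(k,c+1,a+2)$, gives $\Hyp^{2p+1}(\P_T,\Omega_{\rm rel}^{\ge p+1})=0$. So this class comes from $H^{2p}(\P_T,\C)$. As $[\ZZ]$ and the independent classes $[\ZZ_\lambda]$ are rational, the $g_\lambda$ are rational.
\end{proof}

\subsection{Applications to Griffiths groups}

A linear section has degree $2^r$ and $X$ has degree $2^{r+1}$. Since $2p\ne m$, the cycles
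$$
\zeta_\lambda=2\ZZ_\lambda-h^p
$$
are homologically trivial on the fibres. The next result implies Theorem B c).

\begin{cor}
For very general $X$, the $\mu$ cycles $\zeta_\lambda|_X$ are linearly independent modulo algebraic equivalence.
\end{cor}

\begin{proof}
Suppose that $\sum n_\lambda\zeta_\lambda$ is algebraically trivial on a very general fibre. By spreading out we obtain a split base $T$, a smooth projective family of connected curves $\CC\to T$, a cycle $\Gamma\in\CH^p(\XX_\CC)_\Q$ and a divisor $D$ of relative degree zero on $\CC$ such that $\sum n_\lambda\zeta_\lambda=\Gamma_*D$.

The variety $\CC$ is again split. By Theorem \ref{thm:main} there are $g_\lambda\in\Q$ such that the class of $\Gamma-\sum g_\lambda\ZZ_\lambda$ comes from $\P\times\CC^\circ$ over a dense open subset $\CC^\circ\subset\CC$. Move $D$ in its linear equivalence class on the generic fibre, and replace $T$ by an \'etale cover of an open subset. We may then assume that $D$ is a combination of sections of $\CC^\circ\to T$. As $\deg D=0$, the terms $g_\lambda\ZZ_\lambda$ cancel and $\Gamma_*D$ is ambient. By the uniqueness in Theorem \ref{thm:main}, all the $n_\lambda$ vanish.
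\end{proof}

\begin{rmk}
If $\kappa\ge3$ then $H^{2p-1}(X)=0$, so the Abel--Jacobi map does not detect these cycles. The first example is a very general intersection of seven quadrics in $\P^{16}$. This is a Fano variety of dimension $9$ whose Griffiths group of $3$--cycles has rank at least $65892$.
\end{rmk}

\subsection{The Abel--Jacobi map for four quadrics}

\begin{proof}[Proof of Theorem C]
Here $r=3$, $\kappa=2$, $k=1$, $p=N/2-2$ and $\mu=\binom{N+1}3$. The condition $\iota\ge\kappa$ means $N\ge10$. A family of cycles of codimension $p$ that is homologically trivial on the fibres defines a normal function. Its class in $H^1(T,\V)$ is the class of the family \cite[8.2]{Vo3}.

By Theorem \ref{thm:main}, a nonzero integral combination of the $\zeta_\lambda$ has nonzero class in $H^1(T,\V)$. Its normal function is thus not identically zero, and its zero locus is a proper closed subset, which is algebraic by \cite{BP}. There are countably many such combinations. Hence the Abel--Jacobi invariants of the $\zeta_\lambda$ are linearly independent on a very general fibre.

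Conversely, let $\zeta$ be a homologically trivial cycle of codimension $p$ on a very general $X$. By the countability of the components of the relative Hilbert scheme, $\zeta$ is a fibre of a family $\ZZ$ over a split \'etale neighbourhood $T$. By Theorem \ref{thm:main}, $\ZZ'=\ZZ-\sum n_\lambda\zeta_\lambda$ is ambient for suitable $n_\lambda\in\Q$. Over a dense open subset $T^\circ$ we have
$$
[\ZZ']=\sum_{i<p}\gamma_i\,h^i,\qquad\gamma_i\in H^{2p-2i}(T^\circ).
$$
There is no term with $i=p$, because $\ZZ'$ is homologically trivial on the fibres. Computing $f_*([\ZZ']\cdot h^{m-i})$ shows by descending induction that the $\gamma_i$ are classes of algebraic cycles of positive codimension. After shrinking $T^\circ$ we therefore have $[\ZZ']=0$ in $H^{m+1}(\XX_{T^\circ})$.

By functoriality of the Abel--Jacobi map, the invariant of $\ZZ'_t$ for $t\in T^\circ$ comes from $\Ext^1_{\rm MHS}(\Q,H^m(\XX_{T^\circ})(p))$. The restriction map $H^m(\XX_{T^\circ})\to H^m(X_t)$ is zero, as $H^0(T^\circ,\V)=0$ by Theorem \ref{thm:conn}. So the normal function of an integral multiple of $\ZZ'$ takes torsion values on $T^\circ$. By Baire's theorem and analytic continuation it is torsion on $T$. Hence the invariant of $\zeta$ is a rational combination of those of the $\zeta_\lambda$.
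\end{proof}

Let $Z_0\to\P^3$ be the double covering branched along the discriminant surface $\det(\sum y_iQ_i)=0$. Its nodes correspond to the quadrics of corank two. Let $\tilde Z_0$ be the blowup of the nodes.

\begin{cor}
For a very general web of quadrics in $\P^{N-1}$ with $N\ge10$ even, the image of the Abel--Jacobi map of the threefold $\tilde Z_0$ has rank $\binom{N+1}3$, the number of nodes of $Z_0$.
\end{cor}

\begin{proof}
Nagel \cite[5.4]{Na3} has shown that for a general web there is an algebraic correspondence inducing an isomorphism $H^3(\tilde Z_0)\to H^m(X)$. This correspondence and its transpose induce isogenies between the intermediate Jacobians that are compatible with the Abel--Jacobi maps. So the two images have the same rank.
\end{proof}

\end{document}
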